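\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\title{Instability of strong planar shocks in the zero-viscosity limit\\ of multidimensional gas dynamics with negligible sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\bff}{\mathbf f}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\av}[1]{\langle #1\rangle}
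\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The relative entropy method identifies the zero-viscosity limit of a gas as long as the Euler flow is Lipschitz. It needs only that the data converge in $L^2$ and that the sources vanish. We show that in two and three dimensions this principle does not extend to shocks. For every sufficiently strong planar Lax shock we construct smooth, uniformly bounded solutions of the Navier--Stokes--Fourier system, on time intervals exhausting $[0,\infty)$, whose data converge to the shock in every $L^q$, $q<\infty$, and whose body force and heat supply are smaller than every power of the viscosity in every $C^k$ norm. These solutions do not converge to the shock, nor to any deformation of it. The upstream and downstream gases pass through each other in thin layers, the pressure converges to a continuous function of $x/t$, and the entropy production tends to zero. The limit is a measure-valued solution whose barycenter does not solve the Euler equations. The result covers arbitrary smooth transport coefficients and the isentropic gas. The case of identically zero sources remains open.
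\end{abstract}

\tableofcontents

\section{Introduction}

Consider the equations of a viscous, heat-conducting gas,
\begin{equation}\label{nsf}
\begin{aligned}
\del_t\rho+\dv(\rho\bu)&=0,\\
\rho(\del_t\bu+\bu\cdot\nabla\bu)+\nabla p&=\nu\dv\mathbb S+\rho\,\bff,\\
\rho\theta(\del_ts+\bu\cdot\nabla s)&=\nu\big(\mathbb S:\nabla\bu+\dv(\kappa\nabla\theta)\big)+\rho\,r,
\end{aligned}
\end{equation}
where $(x,y)\in\Omega=\R\times\T$, $\T=\R/\mathbb Z$, and $\mathbb S=\mu(\nabla\bu+\nabla\bu^T)+\lambda(\dv\bu)I$. The state is $U=(\rho,\bu,\theta)$ with $\bu=(u,v)$. The body force $\bff$ and the heat supply $r$ will be called the sources. The Euler system, obtained for $\nu=0$ without sources, has the planar shock solutions
\begin{equation}\label{shock}
\bar U(t,x)=U_\pm\qquad\text{for }\pm(x-\sigma t)>0.
\end{equation}
This work asks whether solutions of \eqref{nsf} must approach $\bar U$ as $\nu\to0$, when their data approach $\bar U(0)$ in the energy norm and their sources are negligible. We show that for strong shocks they need not.

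For a Lipschitz limit the answer is affirmative, by the relative entropy method of Dafermos \cite{Da} and DiPerna \cite{Di}. Christoforou and Tzavaras \cite{CT} developed the method for general hyperbolic-parabolic systems and for thermoviscoelasticity, and deduced convergence in the zero-viscosity limit and uniqueness among dissipative measure-valued solutions. Their identity includes the body force and the heat supply. For uniformly bounded solutions it gives convergence whenever the data converge in $L^2$ and the sources tend to zero in $L^1_tL^2_x$.

In one space dimension the method has been carried beyond shock formation by means of weights and shifts. Kang and Vasseur \cite{KV} proved that weak barotropic shocks are stable among inviscid limits, and Chen, Kang and Vasseur \cite{CKV} treated small $BV$ solutions. In several dimensions the entropy inequality does not single out the shock \cite{CDK,KM,KKMM}, although the shocks of an ideal gas are stable under small smooth perturbations \cite{Ma}. This makes selection by viscosity a central question. Contact discontinuities without shear are selected \cite{KVW,FLV}. Curved shocks are limits of specially constructed viscous solutions \cite{GMWZ}. The closest result to ours is that of Chen, Cheng, Vasseur and Wang \cite{CCVW}: weak planar barotropic shocks are stable among two-dimensional inviscid limits, provided the non-planar part of the data is of size $\exp(-C\nu^{-j})$. See also \cite{Wa} for the full system. The solutions in \cite{CDK,KM,KKMM} come from convex integration and are not known to be viscous limits, and some admissible measure-valued solutions are known not to be \cite{GW}.

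We work under the following hypotheses.
\begin{enumerate}
\item[(H$_1$)] \emph{Either the gas is ideal, with $p=\rho\theta$, $s=\frac1{\gamma-1}\log(p\rho^{-\gamma})$ and $1<\gamma<2$, or it is isentropic, with $p=\rho^\gamma$ and $\gamma>1$. In the second case the third equation of \eqref{nsf} is omitted, $r=0$, and $\theta$ stands for $p/\rho$.}
\item[(H$_2$)] \emph{$\mu,\lambda,\kappa$ are smooth functions of $\rho,\theta>0$, and $\mu$, $\mu+\lambda$, $\kappa$ are nonnegative.}
\item[(H$_3$)] \emph{$\bar U$ is a Lax shock with $v_\pm=0$, the upstream state is $U_-$, and $p_+/p_-\ge\Pi_*(\gamma)$, where $\Pi_*$ is the threshold of Proposition~\ref{riemann}.}
\end{enumerate}
The main result is Theorem~\ref{main}. It provides smooth solutions $U^\nu$ with values in a fixed compact set, defined up to times $T_\nu\to\infty$, such that
\[
\|U^\nu(0)-\bar U(0)\|_{L^q(\Omega)}\to0\quad(q<\infty),\qquad \|(\bff^\nu,r^\nu)\|_{C^k}=O(\nu^N)\quad\text{for all }k,N,
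\]
and yet $p^\nu(t,x,y)\to P(x/t)$ locally uniformly for $t>0$, with $P$ \emph{continuous}. Thus the shock is replaced by an expanding smooth transition. Corollary~\ref{noest} rules out every stability estimate for $\bar U$, with or without shifts, in which the sources are weighted by a power of $1/\nu$. Corollary~\ref{notweak} shows that the weak limit is not a solution of the Euler equations. Three-dimensional solutions are obtained by adding a variable on which nothing depends.

The construction has two parts. In Section~\ref{sec2} we study two streams of gas that share one pressure and slide past each other supersonically. For this system the data of a strong shock are resolved by two \emph{rarefaction} waves, at whose outer edges one of the streams disappears. The energy that a shock would dissipate is stored in the relative motion. In Section~\ref{sec3} we realize smoothed versions of these waves as finely layered solutions of \eqref{nsf}. The streams are joined by transition layers of very small mass, and the error is corrected to all orders using only the linearized two-stream system and transport equations. Section~\ref{sec4} contains the main theorem, and Appendix~\ref{app} a standard linear estimate.

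Several ingredients are classical. Single-pressure two-fluid models are surveyed in \cite{SW}. The description of thin layers by many streams goes back to Benney \cite{Be} and Zakharov \cite{Za}; see also Brenier \cite{Br}. DiPerna and Majda \cite{DM} generated Young measures by fine shear flows. Our supersonic condition is the stability condition for compressible vortex sheets \cite{Mi,CS}, and the square-root variables are modelled on \cite{MUK}. That a thin upstream layer can distort a shock on a large scale has been observed in experiments \cite{SC} and in Elling's computations \cite{El}. Vanishing forces are used in the study of incompressible inviscid limits in \cite{BD,CCS}.

Two limitations should be stated. (a) The sources are not zero. The layers are strongly sheared and we do not control their instabilities, so we cannot compare $U^\nu$ with the solution of the source-free problem with the same data. (b) The shock must be strong. Nothing is claimed for the weak shocks considered in \cite{CCVW}.

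\section{The two-stream system}\label{sec2}

\subsection{The equations and their symmetrizability}

It is convenient to describe the gas by $n=p^{1/\gamma}$ and $K=n/\rho$. Then $\theta=Kn^{\gamma-1}$ and
\begin{equation}\label{vars}
\frac{\nabla p}{\rho}=K\nabla\phi(n),\qquad \phi(n)=\frac{\gamma}{\gamma-1}n^{\gamma-1},\qquad g(n):=\phi'(n)=\gamma n^{\gamma-2}.
\end{equation}
For the ideal gas $s=\frac\gamma{\gamma-1}\log K$, and for the isentropic gas $K=1$. Let $n_\pm$, $K_\pm$ be the values at $U_\pm$. Stream $a$ consists of upstream gas and stream $b$ of downstream gas, so we put $K_a=K_-$ and $K_b=K_+$. The two-stream system is
\begin{equation}\label{two}
\del_tn_j+\del_x(n_ju_j)=0,\qquad \del_tu_j+u_j\del_xu_j+K_j\del_x\phi(n)=0,\qquad n=n_a+n_b,
\end{equation}
for $j=a,b$. The volume fraction and the state of stream $j$ are
\begin{equation}\label{states}
\alpha_j=n_j/n,\qquad U_j=\big(n/K_j,\,(u_j,0),\,K_jn^{\gamma-1}\big).
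\end{equation}
Put $n_j=q_j^2$ and $V=(q_a,u_a,q_b,u_b)$, and replace the first equation of \eqref{two} by
\[
\del_tq_j+u_j\del_xq_j+\tfrac12q_j\del_xu_j=0.
\]
This gives a system $\del_tV+\mathcal A(V)\del_xV=0$ that is smooth also where one $q_j$ vanishes. Define
\[
c_j^2=K_jgn=\gamma K_jn^{\gamma-1},\qquad J=u_a-u_b,\qquad \Theta=\frac{(c_a^{2/3}+c_b^{2/3})^3}{J^2},\qquad \vartheta_j=\frac{K_j^{1/3}}{K_a^{1/3}+K_b^{1/3}}.
\]
The $\vartheta_j$ are constants with sum $1$, and
\begin{equation}\label{theta}
c_j^2/(\vartheta_jJ)^2=\vartheta_j\Theta.
\end{equation}
We work in the supersonic region $\cO=\{V: n>0,\ J>0,\ \Theta<1\}$.

Let $\xi\ne u_a,u_b$ and $d_j=u_j-\xi$. For a vector $\dot V$ write $\dot n_j=2q_j\dot q_j$ and $\dot n=\dot n_a+\dot n_b$. The equation $\mathcal A\dot V=\xi\dot V$ reads
\begin{equation}\label{eig}
\dot u_j=-\frac{K_jg}{d_j}\,\dot n,\qquad \dot q_j=\frac{K_jg\,q_j}{2d_j^2}\,\dot n.
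\end{equation}
Hence $\dot n_j=\Delta_j\dot n$, and $\xi$ is an eigenvalue exactly when
\begin{equation}\label{disp}
\Delta:=\Delta_a+\Delta_b=1,\qquad \Delta_j=K_jg\,n_j/d_j^2.
\end{equation}

\begin{lemma}\label{symm}
The matrix $\mathcal A$ has a smooth symmetrizer on $\cO$. If $q_a,q_b>0$, it has exactly two eigenvalues $\xi_b,\xi_a$ in $(u_b,u_a)$, and
\[
u_b<\xi_b<u_b+\vartheta_bJ<\xi_a<u_a.
\]
For each $j$, the eigenvalue $\xi_j$ and its eigenvector $R_j$, normalized by $\dot q_j=1$, extend smoothly to $q_j=0$.
\end{lemma}

\begin{proof}
Suppose $q_aq_b\ne0$. As a function of $\xi$, $\Delta$ vanishes at infinity, tends to $+\infty$ at $u_a$ and $u_b$, and is strictly convex between them. At $\xi=u_b+\vartheta_bJ$ we have $|d_j|=\vartheta_jJ$, so $\Delta\le\Theta<1$ by \eqref{theta}. Therefore \eqref{disp} has four simple real roots, two of which are located as claimed.

Near a point of $\cO$ with $q_b=0$, set $\xi=u_b+q_bz$. Equation \eqref{disp} becomes
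\[
\frac{K_bg}{z^2}=1-\frac{K_ag\,n_a}{(J-q_bz)^2}.
\]
At $q_b=0$ the right side is the positive number $1-c_a^2/J^2$. So there are two smooth roots $z_-<0<z_+$. Taking $\dot n=q_b$ in \eqref{eig} gives smooth eigenvectors with
\[
(\dot q_b,\dot u_b)=K_bg\Big(\frac1{2z_\pm^2},\frac1{z_\pm}\Big),\qquad (\dot q_a,\dot u_a)=O(q_b).
\]
At $q_b=0$ these span the $(q_b,u_b)$-plane. The root $z_+$ gives the extension of $\xi_b$ and $R_b$. The other two eigenvalues are simple roots of \eqref{disp} near $u_a\pm c_a\ne u_b$. Their eigenvectors with $\dot n=1$ are smooth and have independent $(q_a,u_a)$-components. The case $q_a=0$ is symmetric.

Thus $\mathcal A$ is smoothly diagonalizable near each point of $\cO$. The local symmetrizers are combined by a partition of unity.
\end{proof}

\subsection{Resolution of a strong shock by rarefaction waves}

Let $V^M\in\cO$ have $q_a^M,q_b^M>0$. Denote by $\Gamma_j(q)$ the integral curve of $R_j$ through $V^M$, parametrized by $q=q_j$.

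\begin{lemma}\label{curves}
The curve $\Gamma_j$ is defined and lies in $\cO$ for $0\le q\le q_j^M$. Along it, $\xi_b$ is strictly increasing in $q$ if $j=b$, and $\xi_a$ is strictly decreasing in $q$ if $j=a$. Let $i$ be the other index, and let $[\,\cdot\,]$ denote the absolute difference between the ends of $\Gamma_j$. Then $n_i>0$ on $\Gamma_j$ and
\begin{equation}\label{jumps}
[n]\le\frac{n_j^M}{1-\Theta^M},\qquad [\log n_i]\le\frac{K_i[\phi]}{(\vartheta_iJ^M)^2},\qquad [u_i]\le\frac{K_i[\phi]}{\vartheta_iJ^M}.
\end{equation}
\end{lemma}

\begin{proof}
Where $q_a,q_b>0$ we have $d_b<0<d_a$ and $\dot n=2q_j/\Delta_j>0$. By \eqref{eig}, as $q$ decreases, $n$ and $u_b$ decrease and $u_a$ increases. Hence $J\ge J^M$ and $\Theta\le\Theta^M$. Lemma~\ref{symm} and \eqref{theta} give
\[
|d_i|\ge\vartheta_iJ,\qquad \Delta_i\le\vartheta_i\Theta,\qquad \Delta_j\ge1-\Theta^M.
\]
The bounds \eqref{jumps}, on any portion of the curve, follow by integrating
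\[
dn=\frac{dn_j}{\Delta_j},\qquad d\log n_i=\frac{K_i\,d\phi}{d_i^2},\qquad du_i=-\frac{K_i\,d\phi}{d_i}.
\]
Since $[\phi]\le\phi(n^M)$, the density $n_i$ stays away from zero and $u_i$ is bounded. Also $|\dot u_j|=2(K_jg/\Delta_j)^{1/2}$ is bounded. The curve therefore stays in a compact subset of $\cO\cap\{q_i>0\}$ and continues to $q=0$.

Now differentiate \eqref{disp} with respect to $n$ along the curve. Using \eqref{eig}, and then the Cauchy--Schwarz inequality, we find
\[
\frac{d\xi}{dn}\,\del_\xi\Delta=\frac{2-\gamma}{n}-3\Big(\frac{\Delta_a^2}{n_a}+\frac{\Delta_b^2}{n_b}\Big)\le-\frac{\gamma+1}{n}<0.
\]
By convexity, $\del_\xi\Delta$ is negative at $\xi_b$ and positive at $\xi_a$. This proves the monotonicity.
\end{proof}

\begin{proposition}\label{riemann}
Assume {\rm(H$_1$)}. There is $\Pi_*(\gamma)$ such that, for every shock as in {\rm(H$_3$)}, one can choose $V^M$ so that the end points $V_-=\Gamma_b(0)$ and $V_+=\Gamma_a(0)$ satisfy
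\begin{equation}\label{ends}
(n_a,u_a,n_b)=(n_-,u_-,0)\ \text{ at }V_-,\qquad (n_b,u_b,n_a)=(n_+,u_+,0)\ \text{ at }V_+.
\end{equation}
\end{proposition}

\begin{proof}
By scaling we may assume $p_+=\rho_+=1$, so that $n_+=K_b=1$. Let $\Pi=p_+/p_-$, so that $n_-=\Pi^{-1/\gamma}$. The Rankine--Hugoniot conditions give
\[
J_0:=u_--u_+=\big((1-\Pi^{-1})(\rho_-^{-1}-1)\big)^{1/2}.
\]
Consider the cube $\mathcal B$ of states $V^M$ for which each of the four coordinates
\[
\log\frac{n_a}{n_-},\qquad \frac{u_a-u_-}{J_0},\qquad \log n_b,\qquad \frac{u_b-u_+}{J_0}
\]
has modulus at most $\eta$, where $\eta<1/4$. We let $\Pi\to\infty$.

For the ideal gas, $\rho_-^{-1}\to\frac{\gamma+1}{\gamma-1}$. Hence $K_a\to0$, $\vartheta_a\to0$ and $J_0^2\to\frac2{\gamma-1}$, and
\[
\limsup_{\Pi\to\infty}\ \sup_{\mathcal B}\Theta\le\frac{\gamma(\gamma-1)}{2}\,\frac{e^{(\gamma-1)\eta}}{(1-2\eta)^2}.
\]
Since $\gamma<2$, we can fix $\eta$ so that the right side is less than $1$. For the isentropic gas, $\vartheta_a=\vartheta_b=\frac12$ and $J_0\to\infty$, so $\sup_{\mathcal B}\Theta\to0$. In both cases, uniformly on $\mathcal B$, $\Theta$ stays away from $1$, $\vartheta_a\Theta\to0$, and $\vartheta_bJ$ stays away from $0$.

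On $\Gamma_b$ we use $K_a[\phi]\le (c_a^M)^2/(\gamma-1)$. By \eqref{jumps} and \eqref{theta},
\[
[\log n_a]+\frac{[u_a]}{J^M}\le\frac{2\vartheta_a\Theta^M}{\gamma-1}\to0.
\]
On $\Gamma_a$ we have $[n]\le Cn_-$, hence $[\phi]\le Cn_-$, and so $[\log n_b]+[u_b]\to0$.

Map $V^M\in\mathcal B$ to the first two coordinates of $\Gamma_b(0)$ together with the last two coordinates of $\Gamma_a(0)$. This map is continuous. For large $\Pi$ it differs from the identity by at most $\eta$ in each coordinate. By Brouwer's theorem it has a zero.
\end{proof}

Fix such a $V^M$. The speeds
\[
\xi_-:=\xi_b(V_-)<\xi_b(V^M)<\xi_a(V^M)<\xi_a(V_+)=:\xi_+
\]
define a \emph{continuous} self-similar flow $\mathcal V(x/t)$. It consists of the state $V_-$, a centered rarefaction along $\Gamma_b$, the state $V^M$, a centered rarefaction along $\Gamma_a$, and the state $V_+$. Both streams are present exactly when $\xi_-<x/t<\xi_+$.

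\subsection{Smooth rarefaction waves}\label{smooth}

Let $\omega>0$ be smooth and nondecreasing, with $\omega(x)=e^x$ for $x\le-2$ and $\omega(x)=1$ for $x\ge-1$. For $\delta>0$ and $j=a,b$, solve
\[
\del_tq+\xi_j(\Gamma_j(q))\,\del_xq=0,
\]
with data $q_b^M\omega(x/\delta)$ if $j=b$ and $q_a^M\omega(-x/\delta)$ if $j=a$. By Lemma~\ref{curves} the initial speed is nondecreasing in $x$, so both solutions are global and smooth. The two simple waves $\Gamma_j(q)$ both equal $V^M$ for $\xi_b(V^M)t-\delta\le x\le\xi_a(V^M)t+\delta$. They therefore join into a smooth solution $V^\delta$ of \eqref{two}, with values in $\Gamma_a\cup\Gamma_b$. The method of characteristics shows:
\begin{enumerate}
\item[(V$_1$)] As $\delta\to0$, $V^\delta\to\mathcal V(x/t)$ locally uniformly in $t>0$. Also $\int_{\pm x>0}|V^\delta(0,x)-V_\pm|\,dx\le C\delta$.
\item[(V$_2$)] For fixed $\delta$ and $T$, $V^\delta-V_\pm$ and all its derivatives decay exponentially as $x\to\pm\infty$, uniformly for $t\in[0,T]$. At $t=0$ we have $|\del_x^kn_j|\le C_{k,\delta}\,n_j$.
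\end{enumerate}

\section{Layered flows of a viscous and heat-conducting gas}\label{sec3}

Fix $\delta$ and $T$. In this section $q_j,n_j,u_j,n$ are the components of $V^\delta$, and constants may depend on $\delta$ and $T$ unless we say otherwise. The variable $y$ will be replaced by a coordinate $\zeta\in\R/2\mathbb Z$. All fields are even or odd in $\zeta$, so they are determined by their values on $[0,1]$. We write $\av z=\int_0^1z\,d\zeta$. Stream $a$ occupies $I_a=[0,\frac15]$ and stream $b$ occupies $I_b=[\frac45,1]$.

\subsection{The transition layers}

A smooth flow has to contain a continuum of layers joining the two streams, all accelerated by the same pressure.

\begin{lemma}\label{layers}
There are smooth even functions $u^\sharp(t,x,\zeta)$, $K^\sharp(\zeta)$ and a smooth odd function $w^\sharp(t,x,\zeta)$ such that
\begin{equation}\label{sharp}
\del_tu^\sharp+u^\sharp\del_xu^\sharp+w^\sharp\del_\zeta u^\sharp+K^\sharp\del_x\phi(n)=0,\qquad w^\sharp\del_\zeta K^\sharp=0,
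\end{equation}
and $(u^\sharp,K^\sharp,w^\sharp)=(u_j,K_j,0)$ on $I_j$. The function $K^\sharp$ lies between $K_a$ and $K_b$, and $|u^\sharp|$ is bounded independently of $\delta$ and $T$. All derivatives of $w^\sharp$, $\del_tu^\sharp$ and $\del_xu^\sharp$, including those of order zero, decay exponentially as $|x|\to\infty$.
\end{lemma}

\begin{proof}
For $K$ between $K_a$ and $K_b$, solve $(u_*-\xi_j)\,du_*=-K\,d\phi$ along $\Gamma_b$ from $V_-$ to $V^M$, and then along $\Gamma_a$ to $V_+$. Start from a constant, independent of $K$, that is so large that $u_*\ge\xi_++1$ throughout. Composing with the two simple waves gives a smooth function $u_*(t,x;K)$, bounded independently of $\delta$, which solves
\begin{equation}\label{test}
\del_tu+u\del_xu+K\del_x\phi(n)=0.
\end{equation}

Let $B(\tau)=\exp(-1/(\tau(1-\tau)))$ on $(0,1)$, and let $\beta$ solve $B\beta'=\beta(1-\beta)$ with $\beta(\frac12)=\frac12$. Then $\beta$ increases from $0$ to $1$, and $B$ and $\beta'$ vanish to infinite order at both ends. Suppose $u^0$ and $u^1$ solve \eqref{test} with the same $K$, and put $d=u^1-u^0$. The interpolant $u=u^0+\beta(\tau)d$ satisfies
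\[
\del_tu+u\del_xu+K\del_x\phi(n)=-\beta(1-\beta)\,d\,\del_xd=-(B\,\del_xd)\,\del_\tau u.
\]
This is \eqref{sharp} with $\tau=5\zeta-i$ and $w^\sharp=\frac15B\,\del_xd$.

On $[\frac15,\frac25]$ use this interpolation from $u_a$ to $u_*(\cdot;K_a)$, with $K^\sharp=K_a$. On $[\frac25,\frac35]$ take
\[
K^\sharp=K_a+\beta(5\zeta-2)(K_b-K_a),\qquad u^\sharp=u_*(\cdot;K^\sharp),\qquad w^\sharp=0.
\]
On $[\frac35,\frac45]$ interpolate from $u_*(\cdot;K_b)$ to $u_b$, with $K^\sharp=K_b$. The pieces join smoothly, and the decay follows from (V$_2$).
\end{proof}

\subsection{The small parameters and the distribution of mass}

For small $\eps>0$ we set
\begin{equation}\label{scales}
\nu=\eps^{10},\qquad \ell\in[\eps^2,2\eps^2]\quad\text{with}\quad 1/(2\ell)\in\mathbb N.
\end{equation}
The flow will have period $2\ell$ in $y$, and the transition layers will carry a fraction of order $\eps^2$ of the mass.

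Let $\cS$ be the algebra of families of smooth functions on $[0,T]\times\R\times\R/2\mathbb Z$, indexed by small $\eps$, such that each derivative, including that of order zero, is bounded by $C|\log\eps|^C$. Here $C$ may depend on the derivative. In this section \emph{$O(\eps^k)$ denotes an element of $\eps^k\cS$}, and $O(\eps^\infty)$ an element of $\bigcap_k\eps^k\cS$.

We first switch off the layers far away. Let $\chi=\chi_0(\eps x)$, where $\chi_0\in C_c^\infty(-2,2)$, $0\le\chi_0\le1$, and $\chi_0=1$ on $[-1,1]$. For $\pm x\ge0$ put
\[
u_0=\chi u^\sharp+(1-\chi)u_\pm,\qquad K_0=\chi K^\sharp+(1-\chi)K_\pm,\qquad w=\chi w^\sharp,
\]
and $\hat n_j(x)=\chi\,n_j(0,x)+(1-\chi)\,n_j|_{V_\pm}$. The function $w$ will not be modified again. Let $D_0=\del_t+u_0\del_x+w\del_\zeta$. Lemma~\ref{layers} gives
\begin{equation}\label{base}
D_0u_0+K_0\del_x\phi(n)=O(\eps),\qquad D_0K_0=O(\eps),\qquad \del_xK_0=O(\eps).
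\end{equation}
Indeed, these expressions vanish for $|x|\le1/\eps$. For $|x|\ge1/\eps$, each term either contains $\del_x\chi=O(\eps)$ or is exponentially small.

On $I_j$ we have $w=0$, and $(u_0,K_0)=:(\hat u_j,\hat K_j)$ does not depend on $\zeta$. By \eqref{ends} and (V$_2$),
\begin{equation}\label{far}
(\hat u_a-u_a,\hat K_a-K_a)=O(\eps^\infty)\ \text{ on }\{x\le1/\eps\},\qquad q_a=O(\eps^\infty)\ \text{ on }\{x\ge1/(4\eps)\}.
\end{equation}
The same holds for $b$, with $x$ replaced by $-x$.

Next, for $|\zeta|\le1$ let $M_a(\zeta)=c_\eps\,\beta_1(\zeta)\,\eps^{2\beta_2(\zeta)}$, and let $M_b(\zeta)=M_a(1-\zeta)$. Here $\beta_1,\beta_2$ are fixed, smooth, even functions with values in $[0,1]$. The function $\beta_1$ is supported in $|\zeta|<\frac15$ and equals $1$ for $|\zeta|\le\frac1{10}$. The function $\beta_2$ vanishes near $0$ and equals $1$ for $|\zeta|\ge\frac1{10}$. The constant $c_\eps$ is chosen so that $\av{M_j}=1$. Then
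\[
0\le M_j\le C,\qquad |\del_\zeta^kM_j|\le C_k|\log\eps|^k(M_j+\eps^2).
\]
Define the leading mass density and the initial mass density by
\[
m_0=\sum_j\frac{M_jn_j}{K_j},\qquad m^{\rm in}=\frac1{K_0}\Big((1-\eps^2)\sum_jM_j\hat n_j+\eps^2(\hat n_a+\hat n_b)\Big).
\]
By (V$_2$), $|\del_x^k\hat n_j|\le C_k(\hat n_j+\eps^2)$. Hence every derivative of $m^{\rm in}$ is bounded by $C|\log\eps|^Cm^{\rm in}$. Together with \eqref{far} this yields
\begin{equation}\label{min}
c\eps^2\le m^{\rm in}\le C,\qquad \log m^{\rm in}\in\cS,\qquad m^{\rm in}=m_0|_{t=0}+O(\eps^2),\qquad \av{K_0m^{\rm in}}=\hat n_a+\hat n_b.
\end{equation}

\subsection{The equations in layer coordinates}

\begin{definition}
A family $Z=(u,K,\psi)$ of even functions is \emph{admissible} if:
\begin{enumerate}
\item[(i)] $Z=(u_0,K_0,0)+O(\eps)$, and $(u,K)=(u_0,K_0)$ at $t=0$;
\item[(ii)] for some $C$, $Z=(u_\pm,K_\pm,0)$ when $\pm x\ge2/\eps+C$.
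\end{enumerate}
In the isentropic case we also require $K\equiv1$. A quantity $\cR[Z]$ is \emph{tame} if it belongs to $\cS$ for each admissible $Z$, and if $Z_1-Z_2=O(\eps^k)$ with $k\ge1$ implies $\cR[Z_1]-\cR[Z_2]=O(\eps^k)$.
\end{definition}

Sums, products, derivatives and $\zeta$-averages of tame quantities are tame. So are periodic $\zeta$-primitives, and smooth functions of tame quantities that range in a compact interval of the domain of the function. The exponential of a tame quantity that is bounded above is tame as well.

For admissible $Z$, put $D=\del_t+u\del_x+w\del_\zeta$, and let $m=m[u]$ solve
\begin{equation}\label{mass}
\del_tm+\del_x(mu)+\del_\zeta(mw)=0,\qquad m|_{t=0}=m^{\rm in}.
\end{equation}

\begin{lemma}\label{masslem}
We have $c\eps^2\le m\le C$, and both $m$ and $\eps^2/m$ are tame. Moreover,
\begin{equation}\label{mlead}
m=m_0+O(\eps),\qquad \av{Km}=n+O(\eps).
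\end{equation}
\end{lemma}

\begin{proof}
All derivatives of $u$ and $w$ are bounded uniformly in $\eps$, and $D\log m=-\del_xu-\del_\zeta w$. So \eqref{min} and Lemma~\ref{lin} give the bounds on $m$, and also $\log m\in\cS$. For two admissible families, with $D_1$ the operator of the first,
\[
D_1(\log m_1-\log m_2)=-(u_1-u_2)\,\del_x\log m_2-\del_x(u_1-u_2).
\]
Thus $\log m$ is tame. Hence so are $m$ and $\eps^2/m$, whose logarithms are bounded above.

By \eqref{two} and \eqref{far},
\[
\del_tm_0+\del_x(m_0u_0)+\del_\zeta(m_0w)=\sum_jK_j^{-1}M_j\,\del_x\big(n_j(\hat u_j-u_j)\big)=O(\eps^\infty).
\]
Since $u-u_0=O(\eps)$, Lemma~\ref{lin} gives $m-m_0=O(\eps)$. Finally, $\av{K_0m_0}=\sum_j\hat K_jn_j/K_j=n+O(\eps^\infty)$.
\end{proof}

We associate a flow with $Z$ as follows. Set
\begin{equation}\label{flow}
\begin{gathered}
N=e^{\eps^3\psi}\big\langle Km\,e^{-\eps^3\psi}\big\rangle,\qquad h=\frac{Km}{N},\qquad Y=\int_0^\zeta h\,d\zeta',\\
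y=\ell Y,\qquad \bu=(u,\ell DY),\qquad \rho=\frac NK=\frac mh,\qquad p=N^\gamma,\qquad \theta=\frac p\rho.
\end{gathered}
\end{equation}
We have $h>0$ and $\av h=1$. So $(t,x,\zeta)\mapsto(t,x,y)$ is a diffeomorphism, and $U=(\rho,\bu,\theta)$ is a smooth function of $(t,x,y)$ with period $2\ell$ in $y$. By \eqref{scales} it is defined on $[0,T]\times\Omega$.

The diffeomorphism carries $D$ to $\del_t+\bu\cdot\nabla$, and it carries $\ell m\,dx\,d\zeta$ to $\rho\,dx\,dy$. Hence \eqref{mass} says that \emph{the continuity equation holds exactly}. We define $\bff=(f_1,f_2)$ and $r$ by the other equations in \eqref{nsf}.

For $\pm x\ge2/\eps+C$, with a larger $C$, the function $m$ depends only on $\zeta$. There $N=n_\pm$ by \eqref{min}, and $DY=0$. Consequently
\begin{equation}\label{supp}
U=U_\pm,\qquad \bff=0,\qquad r=0\qquad\text{for }\pm x\ge2/\eps+C.
\end{equation}

We measure the sources by
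\[
E_1=f_1,\qquad E_2=\frac{(\gamma-1)K}{\gamma\theta}\,r,\qquad E_3=\frac{\ell m}{\gamma\eps^3p}\,f_2.
\]
By the reflection symmetry, $E_1$ and $E_2$ are even in $\zeta$ and $E_3$ is odd.

\begin{lemma}\label{structure}
There are tame quantities $\cR_1,\cR_2,\cR_3$ such that
\begin{equation}\label{E}
E_1=Du+K\del_x\phi(\av{Km})+\eps\cR_1,\qquad E_2=DK+\eps\cR_2,\qquad E_3=\del_\zeta\psi+\eps\cR_3.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{masslem}, the quantities $N$, $h$, $\eps^2/h$, $\del_tY$, $\del_xY$, $DY$ and $U$ are tame, and $N,\rho,\theta$ lie in compact subsets of $(0,\infty)$. The derivatives in the variables $(t,x,y)$ are
\begin{equation}\label{euler}
\del_t-\frac{\del_tY}{h}\del_\zeta,\qquad \del_x-\frac{\del_xY}{h}\del_\zeta,\qquad \frac1{\ell h}\del_\zeta.
\end{equation}
Each is $\eps^{-4}$ times an operator with tame coefficients. Hence every term of \eqref{nsf} containing $\nu=\eps^{10}$ is $\eps^2$ times a tame quantity. This proves the formula for $E_2$. In the isentropic case that formula is trivial, with $\cR_2=0$.

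The difference $\phi(N)-\phi(\av{Km})$ is $\eps^3$ times a tame quantity, and $\av{Km}$ does not depend on $\zeta$. Also $\eps^2\del_xY/h$ is tame. By \eqref{vars} and \eqref{euler}, the formula for $E_1$ follows.

Finally, $\del_\zeta p=\gamma\eps^3p\,\del_\zeta\psi$, so that
\[
f_2=\ell D^2Y+\frac{\gamma\eps^3p}{\ell m}\,\del_\zeta\psi-\frac\nu\rho(\dv\mathbb S)_2.
\]
After multiplication by $\ell m/(\gamma\eps^3p)$, the first and last terms carry the factors $\ell^2\eps^{-3}\le4\eps$ and $\ell\eps^{-3}\eps^2\le2\eps$.
\end{proof}

\subsection{The linearized problem}

For $Z'=(u',K',\psi')$, let $m'$ solve
\begin{equation}\label{mprime}
\del_tm'+\del_x(m'u_0+m_0u')+\del_\zeta(m'w)=0,\qquad m'|_{t=0}=0.
\end{equation}
Define $L=(L_1,L_2,L_3)$ by
\[
\begin{aligned}
L_1Z'&=D_0u'+u'\del_xu_0+K'\del_x\phi(n)+K_0\del_x\big(g(n)\av{K_0m'+K'm_0}\big),\\
L_2Z'&=D_0K',\qquad L_3Z'=\del_\zeta\psi'.
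\end{aligned}
\]
Suppose $k\ge1$, $Z'\in\cS$, and both $Z$ and $Z+\eps^kZ'$ are admissible. Then
\begin{equation}\label{linearize}
E[Z+\eps^kZ']=E[Z]+\eps^kLZ'+O(\eps^{k+1}).
\end{equation}
To see this, note that $\eps^{-k}(m[u+\eps^ku']-m[u])\in\cS$ solves \eqref{mprime} with $u_0$ and $m_0$ replaced by $u+\eps^ku'$ and $m[u]$. By \eqref{mlead} and Lemma~\ref{lin}, it equals $m'+O(\eps)$. Formula \eqref{linearize} now follows from \eqref{E}, \eqref{mlead}, $\del_xK_0=O(\eps)$, and the tameness of the $\cR_i$.

The operator $L$ couples all the layers through the pressure. However, the transition layers do not appear in $m_0$, and this allows us to invert $L$ using only the two main streams.

\begin{lemma}\label{inverse}
Let $F=(F_1,F_2,F_3)\in\cS$ be supported in $|x|\le2/\eps+C$, with $F_1,F_2$ even and $F_3$ odd. There is an even $Z'\in\cS$, supported in $|x|\le2/\eps+C'$, such that
\[
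LZ'=F+O(\eps^\infty),\qquad u'=K'=0\ \text{ at }t=0.
\]
If $F_2=0$, then $K'=0$.
\end{lemma}

\begin{proof}
All evolution equations below are solved with zero data. Lemma~\ref{lin} provides the bounds in $\cS$ and the supports.

{\bf Step 1.} Put $\psi'=\int_0^\zeta F_3\,d\zeta'$, which is even and periodic because $F_3$ is odd. Solve $D_0K'=F_2$, and let $G=F_1-K'\del_x\phi(n)$.

{\bf Step 2.} Solve the following linear system for $(q_j',u_j')(t,x)$, $j=a,b$:
\begin{equation}\label{lintwo}
\begin{aligned}
&\del_tq_j'+u_j\del_xq_j'+\tfrac12q_j\del_xu_j'+u_j'\del_xq_j+\tfrac12q_j'\del_xu_j=0,\\
&\del_tu_j'+\del_x(u_ju_j')+K_j\del_x\big(g(n)\pi\big)=\av{M_jG},\qquad \pi:=2q_aq_a'+2q_bq_b'+\av{K'm_0}.
\end{aligned}
\end{equation}
Its principal matrix is $\mathcal A(V^\delta)$, and $V^\delta$ ranges in a compact subset of $\cO$. By Lemmas~\ref{symm} and~\ref{lin}, the solution lies in $\cS$. The equation for $q_j$ shows that $n_j':=2q_jq_j'$ satisfies
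\begin{equation}\label{nprime}
\del_tn_j'+\del_x(u_jn_j'+n_ju_j')=0.
\end{equation}

{\bf Step 3.} With $\pi$ now known, define $u'$ in all the layers by the transport equation
\begin{equation}\label{uprime}
D_0u'+u'\del_xu_0+K_0\del_x\big(g(n)\pi\big)=G.
\end{equation}
It remains to show that the solution of \eqref{mprime} satisfies
\begin{equation}\label{closure}
\av{K_0m'}=n_a'+n_b'+O(\eps^\infty),
\end{equation}
since then $\av{K_0m'+K'm_0}=\pi+O(\eps^\infty)$ and $L_1Z'=F_1+O(\eps^\infty)$.

{\bf Step 4.} Since $w=0$ on $I_a\cup I_b$, the flow of $D_0$ preserves each $I_j$ and the interval between them. On that interval $m_0=0$, and so $m'=0$. Let $\tilde u_j=\av{M_ju'}$ and $\tilde n_j=K_j\int_{I_j}m'\,d\zeta$. Averaging \eqref{uprime} and \eqref{mprime} gives
\[
\del_t\tilde u_j+\del_x(\hat u_j\tilde u_j)+\hat K_j\del_x\big(g(n)\pi\big)=\av{M_jG},\qquad \del_t\tilde n_j+\del_x(\hat u_j\tilde n_j+n_j\tilde u_j)=0.
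\]
These are the second equation of \eqref{lintwo} and equation \eqref{nprime}, with the same $\pi$ and with $(\hat u_j,\hat K_j)$ in place of $(u_j,K_j)$.

Take $j=a$. By \eqref{far}, the coefficients agree up to $O(\eps^\infty)$ on $x\le1/\eps$. Apply the transport estimate, with finite speed of propagation, first to $\tilde u_a-u_a'$ and then to $\tilde n_a-n_a'$. This gives $\tilde n_a-n_a'=O(\eps^\infty)$ on $x\le3/(4\eps)$. On $x\ge1/(2\eps)$, both $\tilde n_a$ and $n_a'$ are $O(\eps^\infty)$, by the second statement in \eqref{far}. Hence $(\hat K_a/K_a)\tilde n_a=n_a'+O(\eps^\infty)$ everywhere. The same holds for $b$. Since $\av{K_0m'}=\sum_j(\hat K_j/K_j)\tilde n_j$, this proves \eqref{closure}.
\end{proof}

\subsection{Solutions with negligible sources}

The dissipation of a solution on $[0,T]$ is
\[
\mathcal D=\nu\int_0^T\!\!\int_\Omega\Big(\frac{\mathbb S:\nabla\bu}{\theta}+\frac{\kappa|\nabla\theta|^2}{\theta^2}\Big)\,dx\,dy\,dt.
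\]
In the isentropic case the integrand is $\mathbb S:\nabla\bu$.

\begin{proposition}\label{realize}
Assume {\rm(H$_1$)--(H$_3$)}. There are a compact set $\cK\subset\{\rho>0,\ \theta>0\}$ and a constant $C_0$ with the following property. For each integer $k\ge1$ there is $\nu_k>0$ such that, for $0<\nu\le\nu_k$, system \eqref{nsf} has a smooth solution $U:[0,k]\times\Omega\to\cK$ satisfying:
\begin{enumerate}
\item[(i)] $\|(\bff,r)\|_{C^k([0,k]\times\Omega)}\le\nu^k$, and for $\pm x\ge3\nu^{-1/10}$ we have $U=U_\pm$ and the sources vanish;
\item[(ii)] $\|U(0)-\bar U(0)\|_{L^1(\Omega)}\le C_0/k$;
\item[(iii)] $|\nabla U|\le\nu^{-3/7}$ and $\mathcal D\le1/k$;
\item[(iv)] $U$ has a period at most $1/k$ in $y$. For $|x|\le k$ and every Lipschitz function $\Phi$,
\[
|p-n^\gamma|\le\frac1k,\qquad \Big|\int_\T\Phi(U)\,dy-\sum_j\alpha_j\Phi(U_j)\Big|\le\frac{{\rm Lip}\,\Phi}{k},
\]
where $n,\alpha_j,U_j$ are computed from $V^{1/k}(t,x)$.
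\end{enumerate}
\end{proposition}

\begin{proof}
Take $\delta=1/k$ and $T=k$. The family $Z_1=(u_0,K_0,0)$ is admissible, and $E[Z_1]=O(\eps)$ by \eqref{base}, \eqref{mlead} and \eqref{E}.

Suppose $Z_i$ is admissible and $E[Z_i]=O(\eps^i)$. By \eqref{supp} and the parity of $E$, Lemma~\ref{inverse} applies to $F=-\eps^{-i}E[Z_i]$. Then $Z_{i+1}=Z_i+\eps^iZ'$ is admissible, and $E[Z_{i+1}]=O(\eps^{i+1})$ by \eqref{linearize}. We stop at $i=14k+2$ and let $U$ be the flow \eqref{flow} of $Z_i$. From now on $\eps$ is small in terms of $k$.

We have $u=u_0+O(\eps)$, $K=K_0+O(\eps)$, $N=n+O(\eps)$ and $v=O(\eps^2)$. The ranges of $u_0$, $K_0$ and $n$ lie in compact sets that do not depend on $k$. This gives $\cK$.

The sources are $O(\eps^{14k+1})$. By \eqref{euler}, each derivative in $(t,x,y)$ costs a factor $\eps^{-4}$. Their $C^k$ norm is therefore at most $C|\log\eps|^C\eps^{10k+1}\le\nu^k$. With \eqref{supp}, this proves (i).

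In the same way $|\nabla U|\le C|\log\eps|^C\eps^{-4}$, and $\nabla U$ is supported in $|x|\le3/\eps$. Hence $\mathcal D\le C|\log\eps|^C\eps^{10-8-1}$. This proves (iii).

For any function $\Phi$ we have $\int_\T\Phi(U)\,dy=\frac12\int_{-1}^1\Phi(U)\,h\,d\zeta$. For $|x|\le k$, \eqref{mlead} gives $h=\sum_jM_j\alpha_j+O(\eps)$, and $U=U_j+O(\eps)$ on the support of $M_j$. Since $\av h=\sum_j\alpha_j=1$, statement (iv) follows.

At $t=0$ we have $u=u_0$, $K=K_0$, $N=\hat n_a+\hat n_b+O(\eps^3)$ and $h=K_0m^{\rm in}/N$. Let $x<0$ and $e(x)=|V^\delta(0,x)-V_-|$. Then
\[
|U-U_-|\le C_1e(x)+O(\eps^2)\ \text{ on }I_a,\qquad \int_{[0,1]\setminus I_a}h\,d\zeta\le C_1(\hat n_b+\eps^2)\le C_1'(e(x)+\eps^2),
\]
with $C_1,C_1'$ independent of $k$. The case $x>0$ is symmetric. Integrating over $|x|\le3/\eps$ and using (V$_1$), we bound the norm in (ii) by $C_2\delta+C|\log\eps|^C\eps$, with $C_2$ independent of $k$. This proves (ii).
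\end{proof}

\section{Failure of convergence in the zero-viscosity limit}\label{sec4}

\subsection{The main theorem}

Evaluate \eqref{states} on the self-similar flow $\mathcal V(\xi)$ of Section~\ref{sec2}, and define
\[
P(\xi)=n(\xi)^\gamma,\qquad \boldsymbol\Lambda_\xi=\alpha_a(\xi)\,\delta_{U_a(\xi)}+\alpha_b(\xi)\,\delta_{U_b(\xi)}.
\]
The function $P$ is continuous. By \eqref{ends}, $P=p_-$ and $\boldsymbol\Lambda=\delta_{U_-}$ for $\xi\le\xi_-$, while $P=p_+$ and $\boldsymbol\Lambda=\delta_{U_+}$ for $\xi\ge\xi_+$. For $\xi_-<\xi<\xi_+$ the measure $\boldsymbol\Lambda_\xi$ has two distinct atoms.

\begin{theorem}\label{main}
Assume {\rm(H$_1$)--(H$_3$)}. For all small $\nu>0$ there are smooth solutions $U^\nu:[0,T_\nu]\times\Omega\to\cK$ of \eqref{nsf}, with sources $\bff^\nu,r^\nu$, where $\cK\subset\{\rho>0,\ \theta>0\}$ is a fixed compact set. As $\nu\to0$, we have $T_\nu\to\infty$ and:
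\begin{enumerate}
\item[(i)] $\|U^\nu(0)-\bar U(0)\|_{L^q(\Omega)}\to0$ for $1\le q<\infty$.
\item[(ii)] $\nu^{-N}\|(\bff^\nu,r^\nu)\|_{C^k([0,T_\nu]\times\Omega)}\to0$ for all $k$ and $N$. For $\pm x\ge3\nu^{-1/10}$, the sources vanish and $U^\nu=U_\pm$.
\item[(iii)] $|\nabla U^\nu|\le\nu^{-3/7}$, and the total dissipation on $[0,T_\nu]$ tends to zero.
\item[(iv)] $p^\nu\to P(x/t)$ uniformly on compact subsets of $(0,\infty)\times\Omega$. For every $t>0$ and every continuous $\Phi$,
\[
\Phi(U^\nu(t))\rightharpoonup\int\Phi\,d\boldsymbol\Lambda_{x/t}\qquad\text{weakly-$*$ in }L^\infty(\Omega).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that the numbers $\nu_k$ of Proposition~\ref{realize} decrease strictly to $0$. For $\nu_{k+1}<\nu\le\nu_k$, let $T_\nu=k$ and let $U^\nu$ be the solution given by that proposition. Then $k\to\infty$ as $\nu\to0$. Statements (i)--(iii) follow at once; in (i) we interpolate between $L^1$ and $L^\infty$.

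By Proposition~\ref{realize}(iv) and (V$_1$), the pressure converges as claimed. For Lipschitz $\Phi$, the $y$-average of $\Phi(U^\nu(t))$ converges locally uniformly to $\int\Phi\,d\boldsymbol\Lambda_{x/t}$. The period in $y$ tends to zero, so this gives the weak convergence. A continuous $\Phi$ is a uniform limit on $\cK$ of Lipschitz functions.
\end{proof}

\begin{remark}
For positive viscosity and heat conductivity, the planar viscous profiles of Gilbarg \cite{Gi} are source-free solutions that do converge to $\bar U$. The same limiting data and sources therefore produce two different inviscid limits. Hypothesis (H$_2$) also allows $\mu=\lambda=\kappa=0$, so the theorem applies to the Euler equations themselves.
\end{remark}

\subsection{Consequences for the relative entropy method}

On $\cK$ the relative entropy is comparable to the squared Euclidean distance, and this remains so after multiplication by a weight that is bounded above and below. For a measurable front $X:\T\to\R$, let $\bar U_X=U_\pm$ for $\pm(x-X(y))>0$.

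\begin{corollary}\label{noest}
There is $c>0$ such that, for every $t>0$,
\begin{equation}\label{lower}
\liminf_{\nu\to0}\ \inf_X\|U^\nu(t)-\bar U_X\|_{L^2(\Omega)}^2\ge c\,t.
\end{equation}
Consequently, for no $t>0$, no integer $N$ and no function $\varpi$ with $\varpi(0+)=0$ can the estimate
\[
\inf_X\|U(t)-\bar U_X\|_{L^2}\le\varpi\Big(\|U(0)-\bar U(0)\|_{L^2}+\nu+\nu^{-N}\|(\bff,r)\|_{H^N((0,t)\times\Omega)}\Big)
\]
hold for all small $\nu$ and all smooth solutions of \eqref{nsf} with values in $\cK$.
\end{corollary}

\begin{proof}
The pressure is a Lipschitz function on $\cK$. Hence $|U^\nu-\bar U_X|\ge c_1\dist(p^\nu,\{p_-,p_+\})$ for every $X$. By Theorem~\ref{main}(iv), the left side of \eqref{lower} is at least
\[
c_1^2\,t\int_{\xi_-}^{\xi_+}\dist\big(P(\xi),\{p_-,p_+\}\big)^2\,d\xi.
\]
The integral is positive, because $P$ passes continuously from $p_-$ to $p_+$. On the other hand, for $U=U^\nu$ the argument of $\varpi$ tends to zero, by Theorem~\ref{main}(i) and (ii).
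\end{proof}

\begin{corollary}\label{notweak}
The family $\boldsymbol\Lambda_{x/t}$ is a measure-valued solution of the source-free Euler equations, with the Dirac initial data $\delta_{\bar U(0)}$. It conserves entropy locally (energy, in the isentropic case). The weak limit of the conserved variables of $U^\nu$ is not a weak solution of the Euler equations.
\end{corollary}

\begin{proof}
By Theorem~\ref{main}(iii), $\nu|\nabla U^\nu|$ and $\nu|\nabla U^\nu|^2$ tend to zero uniformly. We may thus pass to the limit in the weak forms of the balance laws of mass, momentum, energy and entropy. This proves the first two statements.

Let $\varrho_j=n_j/K_j$ be the mass of stream $j$ per unit volume. The limiting density and momentum are $\varrho=\varrho_a+\varrho_b$ and $\mathsf m=\varrho_au_a+\varrho_bu_b$. The limiting flux of $x$-momentum is $\mathsf m^2/\varrho+P+\mathsf R$, where
\[
\mathsf R=\frac{\varrho_a\varrho_b}{\varrho}(u_a-u_b)^2.
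\]
For the ideal gas the limiting energy is $\mathsf m^2/(2\varrho)+\mathsf R/2+P/(\gamma-1)$. The Euler flux evaluated at the weak limit is therefore $\mathsf m^2/\varrho+P+\frac{\gamma-1}2\mathsf R$. For the isentropic gas $\varrho=n$, and that flux is $\mathsf m^2/\varrho+P$. The two fluxes differ by $\frac{3-\gamma}2\mathsf R$ in the first case and by $\mathsf R$ in the second. Since $\mathsf R$ is positive for $\xi_-<x/t<\xi_+$ and zero elsewhere, $\del_x\mathsf R\ne0$. So the momentum equation fails.
\end{proof}

\begin{remark}
By \cite{CT}, a dissipative measure-valued solution with Dirac data coincides with a Lipschitz solution while the latter exists. Corollary~\ref{notweak} shows that a single strong shock destroys this property, even for measure-valued solutions generated by smooth viscous flows with negligible sources. Any proof that source-free Navier--Stokes flows select such a shock, for general data converging in $L^2$, would have to distinguish zero sources from sources of size $O(\nu^N)$ for every $N$.
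\end{remark}

\appendix
\section{A linear estimate}\label{app}

We use the class $\cS$ and the notation $O(\eps^k)$ of Section~\ref{sec3}.

\begin{lemma}\label{lin}
Consider on $[0,T]$ either of the equations
\[
\del_tz+u\,\del_xz+w\,\del_\zeta z+b\,z=F,\qquad\qquad \del_tz+A\,\del_xz+B\,z=F.
\]
The first is scalar. The second is a system in $(t,x)$ with a uniformly positive symmetrizer. Assume that the coefficients, the symmetrizer and all their derivatives are bounded uniformly in $\eps$. If $F$ and $z|_{t=0}$ are $O(\eps^k)$, then $z=O(\eps^k)$.

Moreover, there is $C$ independent of $\eps$ such that $z$ on an $x$-interval depends only on $F$ and $z|_{t=0}$ in the $C$-neighborhood of that interval. The estimate can be localized accordingly.
\end{lemma}

\begin{proof}
In the scalar case, the flow of $(u,w)$ and its inverse have derivatives bounded uniformly in $\eps$. The claims follow by integrating along characteristics.

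For the system, existence and finite speed of propagation are classical \cite{BS}. Apply the energy estimate to the equation differentiated $i$ times in $x$, on a backward cone whose top is a unit interval. It bounds the $H^i$ norm of $z(t)$ on that interval by the $H^i$ norms of the data and of $F$ on the cone. The constant does not depend on $\eps$ or on the position of the interval. Sobolev's inequality then bounds the $x$-derivatives, and the equation bounds the $t$-derivatives.
\end{proof}

\end{document}
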